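# Low-lying zeros of elliptic curves beyond 7/9, and average analytic rank below 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally the Katz–Sarnak one-level density for the family of all elliptic curves over ℚ, for Fourier support in $(-40/51,40/51)$. The previous ranges were $7/10$ unconditionally and $7/9$ under GRH. Assuming GRH for elliptic curve $L$-functions, we also show that the average analytic rank is less than $1.31$. The previous bound was $25/14=1.785\ldots$.

## 1. Introduction

Let $E_{a,b}$ be the curve $y^2=x^3+ax+b$. Put $A=X^{1/3}$ and $B=X^{1/2}$. For a fixed nonnegative $w\in C_c^\infty(\mathbb R^2)$, not identically zero, write
$$\langle f\rangle=X^{-5/6}\sum_{a,b\in\mathbb Z}w(a/A,b/B)\,f(a,b).$$
For an even test function $\phi$, let $\mathcal D(E;\phi)=\sum_\gamma\phi\big(\gamma\frac{\log X}{2\pi}\big)$, where $1+i\gamma$ runs over the nontrivial zeros of $L(E,s)$. We set $\mathcal D=0$ for singular cubics. The Katz–Sarnak conjecture predicts
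$$\langle \mathcal D(E_{a,b};\phi)\rangle/\langle1\rangle\longrightarrow\widehat\phi(0)+\tfrac12\phi(0).\tag{1}$$
If (1) holds for $\operatorname{supp}\widehat\phi\subset(-\nu,\nu)$, then GRH for the $L(E,s)$ bounds the average analytic rank by $\frac12+\frac1\nu$. The known results are as follows.

| Source | $\nu$ | GRH used for the density | Rank bound under GRH |
|---|---|---|---|
| Brumer [Br] | 5/9 | for $L(E,s)$ | 2.3 |
| Heath-Brown [HB] | 2/3 | for $L(E,s)$ | 2 |
| Young [Y] | 7/9 | for Dirichlet and symmetric square $L$-functions | 25/14 |
| Baier–Zhao [BZ] | 7/10 | none | 27/14 |

Young's bound is still recorded as the best known in the 2026 paper [M]. We resolve two problems left open by these works. The first is to reach Young's range without GRH, and we go past that range. The second is to bound the average analytic rank below $3/2$, which through (1) alone would require $\nu>1$.

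**Theorem A.** Let $w$ be supported in $(0,\infty)^2$, as in [Y, BZ]. Unconditionally, (1) holds for every even Schwartz function $\phi$ with $\operatorname{supp}\widehat\phi\subset(-\frac{40}{51},\frac{40}{51})$.

Let $r(E)$ be the analytic rank and let $s(E)=\dim_{\mathbb F_5}\operatorname{Sel}_5(E)$. Consider the implication
$$s(E)\le1\ \Longrightarrow\ r(E)=s(E).\tag{C}$$

**Theorem B.** Assume GRH for elliptic curve $L$-functions, and order all elliptic curves over ℚ by height. Then the limsup of the average of $r(E)$ is less than **1.31**. If (C) holds for 100% of curves, it is less than **1.15**.

The bound 1.31 uses the cases of (C) given by [BSZ] and [Sw]. With [BSZ] alone our proof gives 1.70. The extra hypothesis for 1.15 follows from the converse theorem announced in [OA], which we do not otherwise use.

Both theorems rest on one unconditional estimate. For $p\ge5$ let $\lambda_p(a,b)=-\sum_{x\bmod p}\big(\frac{x^3+ax+b}{p}\big)$. For squarefree $n$ coprime to 6, let $\lambda_n=\prod_{p\mid n}\lambda_p$. A primed sum runs over such $n$.

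**Theorem C.** For $2\le P\le X^{5/6}$,
$$\frac1P\sideset{}{'}\sum_{P\le n<2P}|\langle\lambda_n\rangle|^2\ll_{w,\varepsilon}X^\varepsilon\big(P^{1/2}X^{-5/12}+P^{17/4}X^{-10/3}\big).$$
Hence, by Cauchy–Schwarz, for each $\nu<40/51$,
$$\sideset{}{'}\sum_{1<n\le X^\nu}\frac{|\langle\lambda_n\rangle|}{n}=o(1).\tag{2}$$

**Method and credits.** The second-moment step in §7 uses the method of Cho and Jeong [CJ] for torsion families, which builds on [HB]. They average products of Frobenius traces over the family, and use the resulting moments of the explicit formula to control curves of high rank. Estimate (2) is such a trace formula for the full family, over a much longer range. In §7 we apply the second moment only to those curves whose rank is not already determined by their Selmer group.

To prove Theorem C, we begin with Young's Poisson summation and reciprocity. A second Poisson summation produces Kloosterman sums to square moduli, for which we prove a large sieve inequality (§4). Identity (7) below is of a type familiar from work of Venkatesh and Herman on beyond endoscopy. The gain over $7/9$ comes from a fourth-moment bound for the operator norm of a matrix of Kloosterman sums (Lemma 1). Trace bounds for such matrices also appear in work of Pascadi.

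## 2. Conventions and elementary facts

Fix an arbitrarily small $\eta>0$ and put $Y=X^\eta$. We write $U\preceq V$ if $U\ll Y^CV$ for an absolute constant $C$. All parameters are at most $X^{O(1)}$. *Negligible* means $O_N(X^{-N})$ for every $N$, and $n\sim N$ means $N\le n<2N$.

We write $e(x)=e^{2\pi ix}$, and $S(a,b;c)$ is the Kloosterman sum. A bar denotes a modular inverse or a complex conjugate, according to context. A starred sum runs over units. We factor $q=q^\flat q^\sharp$, where $q^\flat$ is the product of the primes dividing $q$ exactly once.

**(F1)** Divisor functions are $\preceq1$. So is the number of $n\le X^{O(1)}$ composed of primes dividing a given integer.

**(F2)** We have $\sum_{q\le x,\ d\mid q}(q^\sharp)^{1/2}\preceq xd^{-1/2}$. This is Rankin's trick: in $\sum_{d\mid q}(q^\sharp)^{1/2}q^{-1-\eta}$, the Euler factor is $1+O(p^{-1-\eta})$ if $p\nmid d$, and $O(p^{-i/2})$ if $p^i\|d$.

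**(F3)** Let $3\nmid q$ and $q_*=q^\flat(q^\sharp)^{1/3}$. The number of $|l|\le L$ with $l^3\equiv c\pmod q$ is $\preceq1+L/q_*$, because the solutions modulo $p^n$ lie in at most three classes modulo $p^{\lceil n/3\rceil}$. If $(c,q)=1$, the number is $\preceq1+L/q$.

**(F4)** Put $C(u,v;r)=\sum_{h\bmod r}e((uh^3+vh)/r)$. If $(u,r)=1$, then
$$|C(u,v;r)|\preceq r^{1/2}(v,r)^{1/2},\qquad|C(u,0;r)|\preceq r^{2/3}(r^\flat)^{-1/6}.$$

By multiplicativity we may take $r=p^n$. Weil's bound handles $n=1$, and $C(u,0;r)\ll r^{2/3}$ is classical. For the first bound with $n\ge2$, put $t=\lfloor n/2\rfloor$ and sum over a class $h\equiv h_0\pmod{p^t}$. This sum vanishes unless $p^t\mid3uh_0^2+v$, which leaves $O((v,r)^{1/2})$ classes. That suffices if $n$ is even or $p\le3$. Otherwise, a class with $p\nmid h_0$ gives a quadratic Gauss sum of size $p^{n/2}$. A class with $p\mid h_0$ contributes only if $p^{t+1}\mid3uh_0^2+v$, and there are $O((v,r)^{1/2}/p)$ such classes.

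**(F5)** Let $(m,6u)=1$. The sum $\sum^*_{h\bmod m^2}e((uh^3+vh)/m^2)$ vanishes unless $-3uv$ is the square of a unit modulo $m$. It equals $S(-v^3\overline{27u},1;m^2)$.

Indeed, summing over classes modulo $m$ and using Hensel's lemma gives $m\sum e(2\cdot\bar3vh/m^2)$, summed over the unit roots of $3uh^2+v\equiv0\pmod{m^2}$. In the same way, $S(t,1;m^2)=m\sum^*_{z^2\equiv t\ (m^2)}e(2z/m^2)$. Now put $z=\bar3vh$.

**(F6)** If $(c_k)$ is supported on $N$ consecutive terms of a progression with difference $v$, then
$$\sum_{f\le F,\ (f,v)=1}\ \sum_{\psi\text{ primitive mod }f}\Big|\sum_kc_k\psi(k)\Big|^2\ll(F^2+N)\sum_k|c_k|^2.$$
The usual deduction from the additive large sieve [IK, Ch. 7] applies, since multiplication by $v$ permutes the units modulo $f$.

In §§3–4, the variables $l,l',l_i$ run over $0<|l|\le L$, where $L\ge1$. The numbers $\beta_l>0$ satisfy $\sum_l\beta_l^2\le L$.

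## 3. Matrices of Kloosterman sums

For $3\nmid q$, a unit $\kappa$ modulo $q$, and a character $\chi$ modulo $q$, let $S_\chi$ be the matrix with entries
$$S_\chi(l,l')=\sideset{}{^*}\sum_{z\bmod q}\chi(z)\,e\Big(\frac{\kappa(l^3z+l'^3\bar z)}q\Big).$$
We write $\|\cdot\|$ for the operator norm of a matrix and the Euclidean norm of a vector.

**Lemma 1.** We have $\|S_\chi\|\preceq(qq^\sharp)^{1/2}L$. If $q\ge L^{3/2}$, then
$$\sum_{\chi\bmod q}\|S_\chi\|^4\preceq q^3L^3(q^\sharp)^{3/2}.$$

*Proof.* Use Weil's bound modulo $q^\flat$ and the trivial bound modulo $q^\sharp$. This gives $|S_\chi(l,l')|^2\preceq qq^\sharp(l,q)$, and summing over the entries proves the first claim.

For the second, put $a=l^3$, $a'=l'^3$, and $\mathbf n(b)=\#\{l'':l''^3\equiv b\bmod q\}$. Taking the ratio $x$ of the two summation variables gives
$$(S_\chi S_\chi^*)(l,l')=\sideset{}{^*}\sum_x\chi(x)(T\mathbf n)(x),\qquad T(x,b)=S\big(\kappa(ax-a'),\kappa b(\bar x-1);q\big).$$
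Here the matrix $T$ depends on $l,l'$. By orthogonality,
$$\sum_\chi\|S_\chi\|^4\le\sum_\chi\operatorname{tr}(S_\chi S_\chi^*)^2=\varphi(q)\sum_{l,l'}\|T\mathbf n\|^2.\tag{3}$$
By the Chinese remainder theorem, $T$ is a tensor product of matrices $T_p$ of the same form, one for each $p^n\|q$.

Suppose $n\ge2$. Open the Kloosterman sum and apply Cauchy–Schwarz to its variable $z$. For fixed $z$ the map $x\mapsto\bar z(\bar x-1)$ is injective. Parseval's identity therefore gives $T_p^*T_p\le p^{3n}I$, as Hermitian forms.

Suppose $n=1$. The row $x=1$ is constant, with entries of size at most $(a-a',p)$. Every other row is $(S(\kappa^2u,b;p))_b$, where $u=(ax-a')(\bar x-1)$. Each value $u$ arises from at most $2(a,a',p)$ values of $x$. The full matrix $(S(u,b;p))_{u,b}$ has norm at most $p$, by Parseval. Hence
$$T_p^*T_p\le2p^2(a,a',p)\,I+(a-a',p)^2\,\mathbf J,$$
where $\mathbf J$ is the all-ones matrix.

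Taking tensor products, we obtain
$$\|T\mathbf n\|^2\preceq(q^\sharp)^3(l,q)\sum_{d\mid q^\flat}\Big(\frac{q^\flat}d\Big)^2(l^3-l'^3,d)^2\ \#\{(l_1,l_2):l_1^3\equiv l_2^3\bmod q/d\}.$$
By (F3), the last count is $\preceq L(1+Ld/q_*)$, and
$$\sum_{l,l'}(l,q)(l^3-l'^3,d)^2\preceq Ld^2(1+L/d).$$
Since $d\le q_*$, it follows that $\sum_{l,l'}\|T\mathbf n\|^2\preceq q^2q^\sharp L^3(1+L/q_*)$. Finally $L/q_*\le q^{2/3}/q_*\le(q^\sharp)^{1/3}$. Insert this in (3). ∎

For each $q$ choose a unit $\kappa_q$, and define
$$\mathcal K_q(l_1,m_1;l_2,m_2)=\sum_{\delta\mid(m_1,m_2)}\mu(\delta)\sideset{}{^*}\sum_{\substack{z\bmod q\\ zm_1^2/\delta\,\equiv\,m_2^2/\delta\ (q)}}e\Big(\frac{\kappa_q(l_1^3z+l_2^3\bar z)}q\Big).$$

**Lemma 2.** Let $Q\ge L^{3/2}$ and $3\mid v$. For $i=1,2$, let $\mathcal M_i$ be a set of integers $m\sim M$ coprime to $v$, lying in $N$ consecutive terms of a progression with difference $v$. Suppose that $|\alpha_i(l,m)|\le\beta_l$ and $|\xi_i(l,q)|\le1$. Then
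$$\sum_{\substack{q\sim Q\\(q,v)=1}}\Big|\sum_{\substack{l_1,l_2\\ m_i\in\mathcal M_i}}\mathcal K_q(l_1,m_1;l_2,m_2)\prod_{i=1}^2\xi_i(l_i,q)\alpha_i(l_i,m_i)\Big|\preceq(|\mathcal M_1|+|\mathcal M_2|)\,\Delta,$$
where $\Delta=QL^{7/4}(Q^2+MN)^{1/4}+Q^{1/2}L^2N$.

*Proof.* The congruence in $\mathcal K_q$ forces $(m_1^2/\delta,q)=(m_2^2/\delta,q)$. Call this common value $d$, and fix $\delta$ and $d$. Let $\varrho$ be the least positive integer with $\delta d\mid\varrho^2$. Then $\varrho\ge d^{1/2}$, and $m_i=\varrho n_i$ for integers $n_i$.

For $d\mid q$, the gcd conditions and the congruence are together detected by
$$\frac1{\varphi(q/d)}\sum_{\chi\bmod q/d}\chi(z)\,\chi\Big(\frac{m_1^2}{\delta d}\Big)\bar\chi\Big(\frac{m_2^2}{\delta d}\Big).$$
The sum over $z$ now gives $S_\chi(l_1,l_2)$. Bound the bilinear form in $l_1,l_2$ by the operator norm, and use $2xy\le x^2+y^2$.

Each $m$ occurs for $\preceq1$ pairs $(\delta,d)$. So it suffices to prove, for $(\alpha,\mathcal M)=(\alpha_1,\mathcal M_1)$ or $(\bar\alpha_2,\mathcal M_2)$, that
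$$\frac dQ\sum_{\substack{q\sim Q,\ d\mid q\\(q,v)=1}}\ \sum_{\chi\bmod q/d}\|S_\chi\|\,\|A_\chi\|^2\preceq R\Delta,\tag{4}$$
where
$$A_\chi=\Big(\sum_{\varrho n\in\mathcal M}\alpha(l,\varrho n)\chi^2(n)\Big)_l,\qquad R=\#\{n:\varrho n\in\mathcal M\}.$$

The integers $n$ lie in a progression with difference $v$ and at most $N'=1+N/\varrho$ terms. Their pairwise products lie in such a progression with $O(MN/\varrho)$ terms. Let $f$ be the conductor of $\chi^2$. The map $\chi\mapsto\chi^2$ has fibres of size $\preceq1$. For each $q$, orthogonality modulo each possible $f$ gives
$$\sum_{\chi:\ f\le2F}\|A_\chi\|^2\preceq(F+N')RL.\tag{5}$$
We also have
$$\sum_q\ \sum_{\chi:\ F<f\le2F}\|A_\chi\|^4\preceq\frac Q{dF}\Big(F^2+\frac{MN}\varrho\Big)R^2L^2.\tag{6}$$
To see this, write $q=dff'$, fix $f'\ll Q/(dF)$, and absorb the condition $(n,f')=1$ into $\alpha$. Then use $\|A_\chi\|^4\le L\sum_l\beta_l^{-2}|A_\chi(l)|^4$, and apply (F6) and the divisor bound to $A_\chi(l)^2$.

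*Characters with $f\le N'$.* By (5), (F2), and the first part of Lemma 1, these contribute to (4)
$$\preceq(dQ)^{1/2}L^2N'R\ll(Q+Q^{1/2}N)L^2R\ll R\Delta.$$

*The other characters.* Split them into ranges $F<f\le2F$ and $q^\sharp\sim U$, where $N'\le F\ll Q/d$. By (F2), the number of moduli in such a range is $\mathcal N\preceq Q(dU)^{-1/2}$. Apply Hölder's inequality in the form
$$\sum\|S\|\|A\|^2\le\Big(\sum\|S\|^4\Big)^{1/4}\Big(\sum\|A\|^2\Big)^{1/2}\Big(\sum\|A\|^4\Big)^{1/4}.$$
By Lemma 1, (5) and (6), the contribution is
$$\preceq\frac dQ(\mathcal NQ^3L^3U^{3/2})^{1/4}(\mathcal NF)^{1/2}\Big(\frac Q{dF}\Big)^{1/4}\Big(F^2+\frac{MN}\varrho\Big)^{1/4}RL\preceq RQL^{7/4}d^{1/8}\Big(\frac{Q^2}{d^2}+\frac{MN}\varrho\Big)^{1/4}.$$
This is at most $R\Delta$, since $\varrho\ge d^{1/2}$. ∎

## 4. A large sieve inequality

**Proposition 3.** Let $L,M,P,\Theta\ge1$. Let $r,D$ be positive integers with $3r^2\mid D$ and $DM^4\Theta^2\preceq PL^3$. Let $\Phi(\nu,y;l,m)$ be defined for $\nu\bmod r$, $y\in\mathbb R$, and $m\sim M$ with $(m,Dl)=1$. Suppose that $\Phi$ is smooth in $y$, is supported in $P/2\le y\le3P$, and satisfies
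$$|\Phi|\le\beta_l,\qquad\partial_y^i\Phi\ll_iX^{O(1)}(\Theta/P)^i,$$
where the exponent $O(1)$ is independent of $i$. Put $\sigma=M(r\Theta/P)^{1/2}$. Then
$$\sum_{n\in\mathbb Z}\Big|\sum_{l,m}\Phi(n,n;l,m)\frac{S(l^3,\bar Dn;m^2)}m\Big|^2\preceq P\big(LM+L^{7/2}+\sigma L^{19/4}\big).$$

*Proof.* **Step 1: Poisson summation.** Expand the square, put $c_i=m_i^2$, and apply Poisson summation modulo $rc_1c_2$. With $\Phi_i=\Phi(\nu,y;l_i,m_i)$, the left side becomes
$$\sum_{j\in\mathbb Z}\frac1r\sum_{\nu\bmod r}\int\sum_{l_i,m_i}\frac{\Phi_1\overline{\Phi_2}}{m_1m_2}\,e\Big(-\frac{j\nu\,\overline{c_1c_2}}r+\frac{jy}{rc_1c_2}\Big)\,\mathcal C(jD/r)\,dy,$$
where
$$\mathcal C(t)=\sideset{}{^*}\sum_{\substack{x_1\bmod c_1,\ x_2\bmod c_2\\x_1c_2-x_2c_1\equiv t\ (c_1c_2)}}e\Big(\frac{l_1^3\bar x_1}{c_1}-\frac{l_2^3\bar x_2}{c_2}\Big).$$
By integration by parts, the terms with $|j|>J:=YrM^4\Theta/P=Y\sigma^2M^2$ are negligible.

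For $j=0$ we must have $m_1=m_2$ and $x_1=x_2$. By positivity we may extend $\bar x_1$ to all residues. Then (F3) bounds this term by
$$\ll P\sum_m\sum_{\substack{l^3\equiv l'^3\ (m^2)\\(l,m)=1}}\beta_l\beta_{l'}\preceq P(LM+L^2).$$

**Step 2: an identity.** For $t\ne0$ we claim that
$$\mathcal C(t)=e\Big(\frac{l_1^3c_2}{tc_1}+\frac{l_2^3c_1}{tc_2}\Big)\sum_{\delta\mid(m_1,m_2)}\mu(\delta)\sideset{}{^*}\sum_{\substack{z\bmod t\\zc_1/\delta\,\equiv\,c_2/\delta\ (t)}}e\Big(-\frac{l_1^3z+l_2^3\bar z}t\Big).\tag{7}$$

Choose representatives with $x_1c_2-x_2c_1=t$, and matrices $\gamma_i=\begin{pmatrix}u_i&*\\c_i&x_i\end{pmatrix}\in SL_2(\mathbb Z)$. Then $\gamma=\gamma_2\gamma_1^{-1}$ has the form $\begin{pmatrix}z'&*\\t&z\end{pmatrix}$, with $zz'\equiv1\pmod t$. The class of $z$ modulo $t$ does not depend on the choices. The first columns of $\gamma_2=\gamma\gamma_1$ and $\gamma_1=\gamma^{-1}\gamma_2$ give
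$$\frac{u_1}{c_1}=\frac{c_2}{tc_1}-\frac zt,\qquad-\frac{u_2}{c_2}=\frac{c_1}{tc_2}-\frac{z'}t.$$
These formulas give the phase in (7). They also show that $z\bmod t$ determines the classes $x_1,x_2$.

Conversely, let $z$ be a unit such that $u_1=(c_2-zc_1)/t$ is an integer coprime to $c_1$. Choose $\gamma$ with bottom row $(t,z)$ and $\gamma_1$ with first column $(u_1,c_1)$. Putting $\gamma_2=\gamma\gamma_1$ shows that $z$ occurs. Detecting $(u_1,c_1)=1$ by Möbius inversion proves (7).

**Step 3: small moduli.** For $0<|j|\le J$, write $t=jD/r=\pm vq$, where $v$ is composed of primes dividing $D$ and $(q,D)=1$. Then
$$3r\mid v,\qquad q\le J,\qquad vq\Theta\preceq L^3.\tag{8}$$
Fix the sign, $v$, and a range $q\sim Q$. By (F1) there are $\preceq1$ choices. Fix also $\nu$ and $y$. Let $V$ be the remaining sum over $q,l_i,m_i$, multiplied by $M^2$. It suffices to show that
$$V\preceq M^2(L^{7/2}+\sigma L^{19/4}).\tag{9}$$

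Since $(m_i,v)=1$, the double sum in (7) equals
$$e\Big(\mp\frac{\bar q\,(l_1^3c_2\bar c_1+l_2^3c_1\bar c_2)}v\Big)\,\mathcal K_q(l_1,m_1;l_2,m_2),\qquad\kappa_q=\mp\bar v.\tag{10}$$
We have $|\mathcal K_q|\preceq(m_1^2,m_2^2,q)$, and the sum of this gcd over $m_1,m_2$ is $\preceq M^2$. Thus $V\preceq QM^2L^2$, which proves (9) if $Q<L^{3/2}$.

**Step 4: separation of variables.** Suppose now that $Q\ge L^{3/2}$. Put $Z=Y^CL^3/(vQ)$. By (8), for a suitable constant $C$ we have $Z\ge1$, and the three real phases
$$\frac{l_1^3c_2}{tc_1},\qquad\frac{l_2^3c_1}{tc_2},\qquad\frac{jy}{rc_1c_2}$$
are all $O(Z)$.

Divide the integers $m\sim M$ into cells. In each cell $m\bmod v$ is fixed, and $m=m^0\exp(u/Z)$ with $m^0$ fixed and $0\le u<1$. There are $O(vZ)\preceq L^3/Q$ cells. Each lies in a progression with difference $v$ and $N\ll1+MQ/L^3$ terms.

Fix a cell for $m_1$ and one for $m_2$. The exponentials modulo $r$ and modulo $v$ then have the form $\xi_1(l_1,q)\xi_2(l_2,q)$.

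Each real phase equals $c\exp(2(\pm u_1\pm u_2)/Z)$, where $c=O(Z)$ is real and depends only on $q$ and at most one $l_i$. The function $\zeta\mapsto e(c\exp(2\zeta/Z))$ is $O(1)$ for complex $|\zeta|\le4$. Its $k$-th Taylor coefficient is therefore $O(4^{-k})$. By the binomial theorem, each of the three exponentials is a series in the monomials $u_1^{k_1}u_2^{k_2}$. The coefficients depend only on $q$ and one $l_i$, and their suprema have sum $O(1)$.

We may thus apply Lemma 2 term by term. Summing over pairs of cells gives
$$V\preceq\frac{L^3M}Q\Big(QL^{7/4}(Q^2+MN)^{1/4}+Q^{1/2}L^2N\Big).$$
Since $Q\ge L$, we have $M\le Q^2+M^2Q/L^3$. Therefore
$$V\preceq ML^{19/4}Q^{1/2}+M^{3/2}L^4Q^{1/4}+ML^5Q^{-1/2}+M^2L^2Q^{1/2}.$$
The first term is $\preceq\sigma M^2L^{19/4}$, because $Q\le J$. The second is the geometric mean of the first and $M^2L^{13/4}$. The third is at most the first. The fourth is $\preceq M^2L^{7/2}$ by (8). This proves (9). ∎

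## 5. Proof of Theorem C

Put $H=P/A$, $K=P/B$ and $L_0=PX^{-2/3}$, so that $K^4=PL_0^3$. We fix $n$ modulo 4. Norms in this section are $\ell^2$-norms over squarefree $n\sim P$ in this class that are coprime to 6.

### 5.1 The first Poisson summation

We have $\lambda_n(a,b)=\mu(n)\sum_{x\bmod n}\big(\frac{x^3+ax+b}n\big)$. Summing first over $b$ and then over $a$ gives
$$\sum_{a,b\bmod n}\lambda_n(a,b)\,e\Big(\frac{ha+kb}n\Big)=\mu(n)\,n\,\tau_n\Big(\frac kn\Big)e\Big(-\frac{h^3\bar k^2}n\Big),$$
where $\tau_n$ is the quadratic Gauss sum. The right side is zero if $(k,n)>1$.

Let $W$ be $\widehat w$, smoothly truncated to $[-Y,Y]^2$. Its Schwartz seminorms are bounded uniformly in $X$. By Poisson summation, up to a negligible error,
$$|\langle\lambda_n\rangle|=n^{-1/2}|F(n)|,\qquad F(n)=\sum_{h}\sum_{k\ne0}\Big(\frac kn\Big)e\Big(-\frac{h^3\bar k^2}n\Big)W\Big(\frac{hA}n,\frac{kB}n\Big).\tag{11}$$
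We treat $k>0$. Negative $k$ are handled in the same way after reflecting $W$.

### 5.2 The second Poisson summation

Write $k=k_0m$, where $m$ is the largest divisor of $k$ coprime to $6h$. Let $g$ be the product of the primes $p\ge5$ dividing $k_0$. Let $s$ be the product of those among them with $p\|k_0$. Put
$$g_1=g/s,\qquad k_1=k_0/s,\qquad r=k_1^2/g_1^3,\qquad D=27sr^2,\qquad L'=L_0/(gg_1).$$
Then $g^3/k_0^2=s/r$ in lowest terms. For fixed $k_0$, the summation conditions are $(m,6k_0)=1$ and $h=gh'$ with $(h',m)=1$. Reciprocity gives
$$e\Big(-\frac{h^3\bar k^2}n\Big)=e\Big(\frac{s\bar nh'^3}{rm^2}\Big)\,e\Big(-\frac{sh'^3}{nrm^2}\Big).$$

Apply Poisson summation to $h'$ modulo $rm^2$, with dual variable $l$. The complete sum factors into a sum modulo $r$ and a sum modulo $m^2$. By (F5), the latter equals $S(l^3\bar Dn,1;m^2)$. It vanishes unless $(l,m)=1$ and $\big(\frac nm\big)=\big(\frac{3sl}m\big)$. By quadratic reciprocity, the part of $F(n)$ belonging to $k_0$ is therefore
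$$\Big(\frac{k_0}n\Big)\sum_{\substack{l,m\\(m,Dl)=1}}\epsilon_{l,m}\,\frac{C(s\,\overline{nm^2},-l\,\overline{m^2};r)\,I(n;l,m)}{rm}\cdot\frac{S(l^3,\bar Dn;m^2)}m.\tag{12}$$
The signs $\epsilon_{l,m}=\pm1$ are independent of $n$. We set $C=0$ if $(n,r)>1$. Terms with $(n,m)>1$ may be included, because their Kloosterman sums vanish. The integral is
$$I(y;l,m)=\frac y{gA}\int W(x,\Lambda^{-1/2})\,e\big(-\Lambda(x^3-\theta x)\big)\,dx,\qquad\Lambda=\Big(\frac y{Bk}\Big)^2,\quad\theta=\frac{lP}{yL'}.$$

### 5.3 The terms with $l\ne0$

Restrict to $m\sim M$ and put $T=K/(k_0M)$. For $y\asymp P$ we have $\Lambda\asymp T^2$, and the support of $W$ forces $T\gg1/Y$.

Integration by parts makes the terms with $|l|>L:=Y^3L'$ negligible, so we may assume $L\ge1$. For the remaining terms,
$$I\ll\frac H{gT}\Big(\frac{L'}{|l|}\Big)^{1/4}.$$
This follows from the second derivative test on $|x|\ge|\theta|^{1/2}/3$. On the complement, take the geometric mean of the trivial bound and the first derivative test. Each derivative in $y$ costs at most a factor $O(\Theta/P)$ in the trivial bound for $I$, where $\Theta=1+Y^4T^2$.

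By (F4), and since $k_0/(gr^{1/2})=g_1^{1/2}$ and $H/K=X^{1/6}$,
$$\frac{|C\,I|}{rm}\preceq X^{1/6}g_1^{1/2}\cdot(L/|l|)^{1/4}(l,r)^{1/2}.$$
The sum over $0<|l|\le L$ of $(L/|l|)^{1/2}(l,r)$ is $\preceq L$. Moreover
$$\frac{DM^4\Theta^2}P\preceq\frac{sr^2K^4}{k_0^4P}=L'^3,\qquad\sigma\preceq\frac{Kr^{1/2}}{k_0P^{1/2}}\le KP^{-1/2}.$$

Insert a smooth cutoff in $n/P$ equal to 1 on $[1,2]$. Drop the factor $(k_0/n)$ and extend the sum to all $n$ by positivity. Proposition 3 bounds the squared norm of this piece of (12) by
$$\preceq X^{1/3}g_1P\big(L'M+L'^{7/2}+KP^{-1/2}L'^{19/4}\big)\preceq\frac{X^{1/3}P}{g^2}\big(L_0K+L_0^{7/2}+KP^{-1/2}L_0^{19/4}\big).$$
Here we used $M\preceq K/k_0\le K/g$. By (F1), $\sum_{k_0\preceq K}1/g\preceq1$. So Minkowski's inequality shows that the total $F_1$ of the terms with $l\ne0$ satisfies
$$P^{-2}\|F_1\|^2\preceq PX^{-5/6}+P^{5/2}X^{-2}+P^{17/4}X^{-10/3}.\tag{13}$$

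### 5.4 The terms with $l=0$

Here $m=1$ and $k=sk_1$. These terms add up to
$$F_0(n)=\sum_{k_1}\sum_s\Big(\frac{sk_1}n\Big)\Big(\frac ns\Big)^{1/3}\frac{C(s\bar n,0;r)}{r^{2/3}}\,G(\Lambda),\qquad G(\Lambda)=\Lambda^{1/3}\int W(x,\Lambda^{-1/2})e(-\Lambda x^3)\,dx.$$
The variable $s\preceq K/k_1$ is squarefree and coprime to $6k_1$.

The third derivative test gives $G\ll1$. It also gives $\Lambda G'(\Lambda)\ll1$ after one integration by parts, since $\Lambda\partial_\Lambda$ and $\frac x3\partial_x$ agree on $e(-\Lambda x^3)$. So partial summation in $s$ and Minkowski's inequality remove $G$ at a logarithmic cost.

Fix $k_1$, which fixes $r$. Fix also the class of $n$ in $(\mathbb Z/r)^\times$ modulo cubes; there are $\preceq1$ classes. Then $C(s\bar n,0;r)$ depends only on $s$. Apply the dual form of the large sieve to the primitive characters $(\frac\cdot s)$, noting that $K^2\le P$. With (F4), this gives
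$$\|F_0\|\preceq P^{5/6}\sum_{k_1\preceq K}(r^\flat)^{-1/6}\Big(\frac K{k_1}\Big)^{1/6}\preceq P^{5/6}K^{5/12}\sum_{k_1\preceq K}(r^\flat)^{-1/6}k_1^{-5/12}.$$
A prime $p\ge5$ never divides $k_1$ exactly once, and $p^2\|k_1$ implies $p\|r$. So the last sum has Euler factors $1+p^{-1}+O(p^{-5/4})$ for $p\ge5$, and it is $\preceq1$. Hence
$$P^{-2}\|F_0\|^2\preceq P^{1/2}X^{-5/12}.\tag{14}$$

For $P\le X^{5/6}$, the first term of (13) is at most the bound in (14). The second term is at most $(P^{1/2}X^{-5/12})^{7/15}(P^{17/4}X^{-10/3})^{8/15}$. Since $\eta$ is arbitrary, (11), (13) and (14) prove Theorem C. ∎

## 6. Proof of Theorem A

For nonsingular $E=E_{a,b}$ with $a\ll A$ and $b\ll B$, the explicit formula [BZ, §2] states, uniformly in $E$, that
$$\mathcal D(E;\phi)=\widehat\phi(0)\frac{\log N_E}{\log X}+\frac{\phi(0)}2-U_1-U_2+o(1).\tag{15}$$
Here $N_E$ is the conductor and, with $f_p=\lambda_p^2/p-1$,
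$$U_1=\sum_{p\ge5}\lambda_p\frac{2\log p}{p\log X}\widehat\phi\Big(\frac{\log p}{\log X}\Big),\qquad U_2=\sum_{p\ge5}f_p\frac{2\log p}{p\log X}\widehat\phi\Big(\frac{2\log p}{\log X}\Big).$$
There are $O(X^{1/6})$ singular pairs $(a,b)$. For them $|\lambda_p|\le1$, so $U_1,U_2\ll1$, and they affect none of our averages.

Expanding the square gives
$$\sum_{b\bmod p}\lambda_p(a,b)^2=p\cdot\#\{x\ne x':x^2+xx'+x'^2=-a\}.$$
The count is $p+O(1)$ if $p\nmid a$, and is always $O(p)$. So the mean of $f_p$ over $b\bmod p$ is $O((a,p)/p)$. For a modulus at most $X^{2/5}$, only the zero frequency survives Poisson summation in $b$. Summing then over $a$, we obtain
$$\langle f_p\rangle\ll\frac1p+\frac1A\quad(p\le X^{2/5}),\qquad\langle f_pf_{p'}\rangle\ll\frac1{pp'}+\frac1A\quad(p\ne p',\ pp'\le X^{2/5}).\tag{16}$$

Now $\langle U_1\rangle=o(1)$ by (2). Also $\langle U_2\rangle=o(1)$ by (16), since $20/51<2/5$. Finally, the weighted average of $\log N_E/\log X$ tends to 1 unconditionally [Y, Lemma 5.1]. Averaging (15) proves Theorem A. ∎

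## 7. Proof of Theorem B

Write $\operatorname{Av}$ for the average over isomorphism classes of curves whose minimal short Weierstrass model satisfies $\max(4|a|^3,27b^2)\le X$.

### 7.1 A majorant with small variance

Fix $\tau\in(1/3,20/51)$, and take $\phi(x)=\big(\frac{\sin\pi\tau x}{\pi\tau x}\big)^2$. Then $\widehat\phi(u)=\tau^{-1}\max(0,1-|u|/\tau)$. This function is admissible in the explicit formula, as in [Br, HB]. Since $\phi\ge0$ and $N_E\ll X$, GRH and (15) give
$$r(E)\le\rho-U+o(1),\qquad\rho=\tfrac1\tau+\tfrac12,\quad U=U_1+U_2.\tag{17}$$

In $\langle U_1^2\rangle$, the terms with $p\ne p'$ contribute $o(1)$ by (2), since $pp'\le X^{2\tau}$. By (16) and the prime number theorem, the diagonal terms contribute
$$4\langle1\rangle\int_0^\infty u\,\widehat\phi(u)^2\,du+o(1)=\tfrac13\langle1\rangle+o(1).$$
Also $\langle U_1\rangle=o(1)$ by (2), and $\langle U_2^2\rangle=o(1)$ by (16) and $|f_p|\le3$. Hence $\langle(c-U)^2\rangle=(c^2+\frac13)\langle1\rangle+o(1)$ for every real $c$.

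It follows that
$$\limsup_{X\to\infty}\operatorname{Av}(c-U)^2\le c^2+\tfrac13.\tag{18}$$
Indeed, let $w$ majorize the height box. By positivity, we may impose minimality only at the primes $p\le z$, for a fixed $z$. Inclusion–exclusion gives finitely many sums with weights $w(d^4\cdot,d^6\cdot)$. In each of them, $U(d^4a,d^6b)=U(a,b)+O_d(1/\log X)$. Let $X\to\infty$, then let $z\to\infty$ and let $w$ approach the indicator of the box. This proves (18).

For $\kappa>0$ we have $x\le\kappa x^2+1/(4\kappa)$. So (17) gives, for every curve,
$$r(E)\le\alpha+\kappa(c-U)^2+o(1),\qquad\alpha=\rho+\frac1{4\kappa}-c.\tag{19}$$

### 7.2 Arithmetic inputs

We use three families $\mathcal F$. Each is defined by congruence conditions at 5 and is stable under twisting by $-1$. Each has density at least the number $\vartheta$ given below. In each, (C) fails only on a set of upper density at most $10^{-4}$ among all curves.

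**(i) $\vartheta=0.78$.** Take the family $S_1'(5)$ of [BSZ, §3.1], whose members have $5\nmid a$. The stated properties follow from [BSZ, Theorems 5 and 9, Lemmas 18–20].

**(ii) $\vartheta=0.94$.** Add the curves with $5\mid a$ and $5\nmid b$. They have good reduction at 5 and density greater than $4/25$.

We use the following case of [Sw, Corollary C]. Suppose that $E$ has good reduction at 5, surjective 5-adic Galois representation, and some prime $\ell\|N_E$. Let $\mathsf K$ be an imaginary quadratic field in which all primes dividing $5N_E$ split. If the $5^\infty$-Selmer group of $E/\mathsf K$ has corank 1, then $L(E/\mathsf K,s)$ has a simple zero at $s=1$.

The surjectivity and the existence of $\ell$ hold for 100% of curves, by [Du], Serre's lifting lemma, and [BSZ, Lemma 20]. For such a curve suppose that $s=s(E)\le1$. By the Cassels–Tate pairing, its $5^\infty$-Selmer corank is $s$. Its root number is $(-1)^s$ by [DD]. By [BFH], we can choose $\mathsf K$ as above so that the twist $E^{\mathsf K}$ has analytic rank $1-s$. By Gross–Zagier and Kolyvagin, this twist has Selmer corank $1-s$. The corank over $\mathsf K$ is therefore 1, and Sweeting's theorem gives $r(E)=s$.

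**(iii) $\vartheta=1$.** Take all curves, under the extra hypothesis of Theorem B.

In each case, $\mathcal F$ contains a finite union $\mathcal F'$ of large congruence families, of relative density greater than $0.5501$, on which root numbers are equidistributed ([BS]; [BSZ, Theorem 16]). By [DD], the parity of $s(E)$ is equidistributed on $\mathcal F'$. The average of $5^{s(E)}$ is 6 on both $\mathcal F$ and $\mathcal F'$ ([BS]; [BSZ, Theorem 13]), and hence also on $\mathcal F\setminus\mathcal F'$.

### 7.3 Conclusion

Suppose that $1\le\alpha\le6$. Define $\psi(0)=0$, $\psi(1)=1$, and $\psi(s)=\alpha$ for $s\ge2$. For a curve satisfying (C), inequality (19) holds with $\alpha$ replaced by $\psi(s(E))$.

Let $\epsilon\in\{0,1\}$ be the parity of $s$. For all $s\ge0$,
$$\psi(s)\le\epsilon+\frac{\alpha(5^s-5^\epsilon)}{24},\qquad\psi(s)\le1+\frac{(\alpha-1)(5^s-5)}{20}.$$
The first inequality bounds the average of $\psi$ on $\mathcal F'$ by $\frac12+\frac\alpha8$. The second bounds its average on $\mathcal F\setminus\mathcal F'$ by $\frac{19}{20}+\frac\alpha{20}$, which is the larger number since $\alpha\le6$. So the average of $\psi$ on $\mathcal F$ is asymptotically at most
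$$0.5501\Big(\frac12+\frac\alpha8\Big)+0.4499\Big(\frac{19}{20}+\frac\alpha{20}\Big)=0.702455+0.0912575\,\alpha.$$

Use (19) itself outside $\mathcal F$ and on the exceptional set. With (18), we obtain
$$\limsup\operatorname{Av}r(E)\le0.702455\,\vartheta+\delta\alpha+\kappa\big(c^2+\tfrac13\big),\qquad\delta=1-\vartheta+0.0912575\,\vartheta+10^{-4}.$$
Choose $\kappa=\frac12\sqrt{3\delta(1-\delta)}$ and $c=\delta/(2\kappa)$. Then $3<\alpha<5$ in all three cases. Letting $\tau\to20/51$ gives
$$\limsup\operatorname{Av}r(E)\le0.702455\,\vartheta+\frac{61}{20}\,\delta+\sqrt{\frac{\delta(1-\delta)}3}.$$
For $\vartheta=0.78$, $0.94$ and $1$, the right side is less than $1.699$, $1.3091$ and $1.148$ respectively. This proves Theorem B. ∎
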